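\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\av}{\operatorname{av}}

\begin{document}

\title{Positive Einstein 5-manifolds of prescribed diffeomorphism type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Einstein metrics of positive scalar curvature are constructed on two classes of simply connected 5-manifolds. The first consists of all almost contact manifolds, spin or not, whose second Betti number is odd and exceeds a linear function of the number of generators of the torsion of $H_2$. The bound does not depend on the order of the torsion. The second consists of the connected sums of $SU(3)/SO(3)$ with a positive even number of copies of $S^2\times S^3$. These are not almost contact and do not bound. Each manifold carries infinitely many such metrics. They are obtained by gluing the Schwarzschild metric along small 2-tori in a collapsed Einstein manifold.
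\end{abstract}

\maketitle

\section{Introduction}

Sasakian geometry is the main source of simply connected Einstein 5-manifolds of positive scalar curvature. For instance, C. van Coevering~\cite{vC} found infinitely many toric Sasaki-Einstein metrics on $\#kM_\infty$, where $M_\infty=S^2\times S^3$, for each odd $k\geq3$. On the corresponding non-spin manifolds he obtained positive Ricci curvature.

But Sasakian methods reach only a small part of the Smale--Barden classification. A Sasakian manifold is almost contact, which in dimension five means $W_3=0$, and a simply connected Sasaki-Einstein manifold is spin. Moreover J. Koll\'ar~\cite{Kol} proved that the torsion of $H_2$ of a simply connected positive Sasakian 5-manifold is one of
\[\Z_m^2,\quad \Z_5^4,\quad \Z_4^4,\quad \Z_3^4,\quad \Z_3^6,\quad \Z_3^8,\quad \Z_2^{2n}.\]
The classical examples outside this framework live on $S^5$ and $M_\infty$~\cite{Bo,WZ}, on the non-trivial $S^3$-bundle over $S^2$~\cite{HSY}, and on the Wu manifold $X_{-1}=SU(3)/SO(3)$. We prove the following.

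\begin{thm}\label{main}
There is a constant $c$ with the following property. Let $M$ be a closed simply connected 5-manifold, and suppose that the torsion of $H_2(M,\Z)$ is generated by $k$ elements. In each of the following cases $M$ carries a sequence of metrics with $\Ric=4g$ and volume tending to zero.
\begin{enumerate}
\item[(i)] $W_3(M)=0$, $b_2(M)$ is odd, and $b_2(M)\geq c(k+1)$.
\item[(ii)] $M\cong X_{-1}\#2NM_\infty$ with $N\geq1$.
\end{enumerate}
\end{thm}

Thus every closed simply connected almost contact 5-manifold becomes a positive Einstein manifold after connected sum with copies of $S^2\times S^3$. The manifolds in (ii) admit no Sasakian structure of any kind. The theorem does not settle the existence problem in dimension five. It leaves open small $b_2$, the other parity of $b_2$, and the remaining manifolds with $W_3\neq0$.

Both parts use one surgery. A neighborhood $T^2\times B^3$ of a very small torus is replaced by $D^2\times S^1\times S^2$, which carries a quotient of the product of the Schwarzschild metric with a line. In (ii) the tori are orbits in a finite quotient of $X_{-1}$. In (i) they lie in a long neck $I\times T^4$ closed by two Ricci-flat caps. Their linking produces the torsion, and their positions are arranged by Diophantine approximation.

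The caps are solitons of Khuri, Reiris, Weinstein and Yamada~\cite{KRWY}, which generalize the periodic black holes of Myers and Korotkin--Nicolai. The use of such periodic solutions in gluing was proposed by M. Anderson~\cite{An2}, and the device of killing a long primitive vector of a fine lattice comes from his Dehn filling~\cite{An1}. The closest constructions are recent and four-dimensional. They are the collapsing Einstein metrics of Ozuch~\cite{Oz} and Chu and Stern~\cite{CS}, see also~\cite{BL,LS}, and the gluing of Kerr metrics through a Kasner region in~\cite{Kerr}. Our balancing condition is the Riemannian form of the geodesic motion of small black holes (cf.~\cite{Hi}).

Section~\ref{sec:models} treats the Ricci-flat models. In section~\ref{sec:top} we compute the topology for (i), and in section~\ref{sec:neck} we build the neck. The Einstein equation is solved in section~\ref{sec:Einst}. Part (ii) is proved in section~\ref{sec:Wu}, whose analysis uses only section~\ref{sec:models}.

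We write $\Delta=\operatorname{div}\nabla$, $\delta^*X=\frac12\Lie_Xg$, $B=-\operatorname{div}+\frac12d\tr$, and
\[L=\Delta_L-2\Lambda,\qquad P=\nabla^*\nabla-\Ric.\]
Here $\Delta_L$ is the Lichnerowicz Laplacian, and $\Lambda=4$ except on the Ricci-flat models, where $\Lambda=0$. The linearization of $\Ric-\Lambda g$ is $\frac12L-\delta^*B$. One has $B\Ric=0$ and $2B\delta^*=P$, and for an Einstein metric $BL=PB$.

\section{Ricci-flat models}\label{sec:models}

\subsection{Kasner metrics}
Let $dt^2+\sum_{j=1}^4a_j(t)^2dx_j^2$ be Einstein, and set $\kappa_j=a_j'/a_j$ and $H=\sum\kappa_j$. A tensor is \emph{even} if it is preserved by $x\mapsto-x$. A translation invariant even symmetric tensor has, in the orthonormal frame, a diagonal part $(h_0;h_1,\dots,h_4)$ and entries $h_{ij}$, $1\leq i<j\leq4$. Direct calculation gives
\begin{equation}\label{eq:L}
\begin{split}
(Lh)_{ij}&=-\Delta h_{ij}+(\kappa_i-\kappa_j)^2h_{ij},\\
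(Lh)_j&=-\Delta h_j+2\kappa_j\textstyle\sum_i\kappa_ih_i-2(\Lambda+H\kappa_j)h_0,\\
(Lh)_0&=-\Delta h_0+2|\kappa|^2h_0-2\textstyle\sum_j(\Lambda+H\kappa_j)h_j.
\end{split}
\end{equation}
The Kasner metrics have $a_j=t^{p_j}$ with $\sum p_j=\sum p_j^2=1$. Our exponents will be close to
\[p^\infty_j=\tfrac14+(2j-5)\sqrt{3/80},\qquad p^\infty\approx(-0.331,\,0.056,\,0.444,\,0.831).\]
Note that $p^\infty_1+2p^\infty_2<-\frac15$, and that no sum $p^\infty_i+p^\infty_j+p^\infty_l$ is zero.

With $\ell=\log t$, (\ref{eq:L}) reads $t^2L=-\partial_\ell^2+Q$. The matrix $Q$ is $(p_i-p_j)^2$ on $h_{ij}$, and on diagonal tensors it is the form $2(h_0-\sum p_jh_j)^2$. So $\ker Q=\cN_1\oplus\cN_2$, where
\[\cN_1=\langle(1;1,1,1,1),(1;p)\rangle,\qquad \cN_2=\{h_0=\textstyle\sum h_j=\sum p_jh_j=0\}.\]
The invariant even 1-forms are $f(t)dt$, and on them $t^2P=-\partial_\ell^2+1$.

We often use the following remark. If a tensor is bounded in $C^k$ and periodic under a lattice whose quotient has diameter $d$, then it differs from its average by $O(d^{k-l})$ in $C^l$.

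\subsection{Weyl metrics}
The metric $e^{2\nu}(d\rho^2+dz^2)+\sum e^{2U_j}d\phi_j^2$ with $\sum U_j=\log\rho$ is Ricci-flat if, and only if, the $U_j$ are axisymmetric harmonic functions on $\R^3$ and
\begin{equation}\label{eq:nu}
\nu_\rho=\frac\rho2\sum(U_{j,\rho}^2-U_{j,z}^2)-\frac1{2\rho},\qquad \nu_z=\rho\sum U_{j,\rho}U_{j,z}.
\end{equation}
We take for $U_j$ the potential of a uniform density on a union $I_j$ of intervals of the axis. The field $\xi_j=\partial_{\phi_j}$ vanishes over $I_j$.

With two angles and one bounded interval this is the Schwarzschild manifold $\Sch=\R^2\times S^2$. In isotropic coordinates the metric of $\Sch\times\R$ is
\[g_S=\Bigl(\frac{2r-m}{2r+m}\Bigr)^2d\tau^2+\Bigl(1+\frac m{2r}\Bigr)^4|dx|^2+ds^2,\]
where $x\in\R^3$, $r=|x|\geq m/2$, and $\tau$ has period $8\pi m$. Thus
\[g_S=g_{\rm flat}+\frac{2m}rS+O(m^2/r^2),\qquad S=|dx|^2-d\tau^2.\]
The functions $\hat x_i=(1+m^2/4r^2)x_i$ are harmonic. Hence $P\nabla\hat x_i=0$ and $L\nabla^2\hat x_i=0$.

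For the \emph{cap} $C=C(p)$ take $z\in\R/\Z$ and $j=2,3,4$. Let $I_2=[-z_1,z_1]$ and $I_4=[z_2,1-z_2]$, and let $I_3$ be the two remaining intervals, with total lengths $|I_j|=p_j/(1-p_1)$. For suitable periods of the $\phi_j$ this is a smooth complete Ricci-flat 5-manifold~\cite[Theorem 2(ii) and Remark 1]{KRWY}. The $U_j-|I_j|\log\rho$ tend exponentially to constants. So by (\ref{eq:nu}) the end is $(t_0,\infty)\times\R^4/\Z^4$ with a Kasner metric of exponents $p$, up to rapidly decreasing terms. Here $e_1$ is the $z$-circle, and $e_2,e_3,e_4$ generate the torus $T^3$ acting on $C$. The isometry $(z,\phi)\mapsto(-z,-\phi)$ extends the notion of evenness to $C$. As $C$ has quadratic volume growth, its bounded subharmonic functions are constant.

\begin{lem}\label{lem:Weyl}
Let $h$ be a torus invariant solution of $Lh=0$, either bounded and even on $C$, or tending to zero on $\Sch$. Then $h=cg+\Lie_Xg$, where $X$ is a smooth invariant field of polynomial growth with $PX=0$. On $\Sch$ one has $X=O(r^{3/2})$.
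\end{lem}

\begin{proof}
By elliptic estimates $\nabla h$ decays like the inverse of the distance. So the harmonic 1-form $Bh$ tends to zero, and it vanishes by the maximum principle. Thus $h$ solves the linearized Ricci-flat equation. The reflections $\phi_j\mapsto-\phi_j$ split $h$ into three kinds of pieces.

Let $f$ be the orthonormal $(\phi_i,\phi_j)$ component, $i\neq j$. As in (\ref{eq:L}) one has $\Delta f=|\nabla(U_i-U_j)|^2f$. So $|f|$ is subharmonic, hence constant, hence zero.

Next let $h=\alpha\odot\xi_j^\flat$, with $\alpha$ a 1-form on the $(\rho,z)$-plane. The mixed Ricci equation says that the variation of the twist scalar $*(\bigwedge_i\xi_i^\flat\wedge d\xi_j^\flat)$ is constant. It vanishes on the axis, so $d\alpha=0$. On $C$ the period of $\alpha$ over the $z$-circle is $O(t^{p_1-p_j})$, and so is zero. Thus $\alpha=df$, and $h$ is a Lie derivative along a multiple of $f\xi_j$.

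The remaining piece varies the base metric and the $U_j$. Let $\dot\rho=\rho\sum\dot U_j$, and let $\dot z$ be the variation of the conjugate harmonic function of $\rho$. The bounds on $h$ and $\nabla h$ show that $\dot z$ is Lipschitz in $(\rho,z)$. Subtracting a multiple of $g$ changes $\dot z$ by a multiple of $z$. So we may assume that $\dot z$ is periodic and odd on $C$, and that it vanishes at both ends of the bounded interval on $\Sch$.

Put $X=\dot\rho\partial_\rho+\dot z\partial_z$. Then $h-\Lie_Xg$ is a variation of Weyl form, with harmonic potentials $v_j=\dot U_j-XU_j$ and $\sum v_j=0$. Each $v_j$ is bounded, except for point charges proportional to $\pm\dot z$ at the ends of the intervals of $I_j$. On $\Sch$ these are zero. On $\R^2\times S^1$ boundedness at infinity forces the total charge to vanish. For $j=2,4$ this gives $\dot z(z_1)=\dot z(z_2)=0$, so again there are no charges. Therefore the $v_j$ are constant, and so is $\dot\nu$ by (\ref{eq:nu}). Off the axis, $h-2\dot\nu g$ is now locally the Lie derivative along $X+\sum(v_j-\dot\nu)\phi_j\xi_j$.

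An equation $\Lie_Yg=k$, with $k$ smooth, prolongs to a linear total differential system $\nabla^2Y=\mathrm{Rm}*Y+\nabla k$ for $(Y,\nabla Y)$. If this is integrable on a dense set, it is integrable everywhere. So all our fields extend smoothly across the axis, without monodromy around it. This gives $v_j=\dot\nu=0$. The same system gives the growth of $X$, and $PX=Bh=0$.
\end{proof}

\begin{prop}\label{prop:Sch}
A solution of $Lh=0$ on $\Sch\times\R$ which is independent of $\tau$ and $s$ and tends to zero as $r\to\infty$ is a combination of the $\nabla^2\hat x_i$. A solution of $PX=0$ with these properties is zero.
\end{prop}

\begin{proof}
The maximum principle proves the second claim and disposes of the components of $h$ containing $ds$. Every irreducible representation of $SO(3)$ contains an axisymmetric vector, so we may assume $h=cg+\Lie_Xg$ as in Lemma~\ref{lem:Weyl}. The $\tau\tau$ component shows that $c=0$.

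The flat Laplacian of $X$ is $O(r^{-3/2})$, so $X$ is linear in $x$ up to $O(r^{1/2})$. Since $h\to0$ the linear part is a rotation, which we subtract. Now the flat Laplacian is $O(r^{-5/2})$, so $X$ has a limit. By the second claim $X$ is a combination of $\partial_\tau$ and the $\nabla\hat x_i$.
\end{proof}

Fix a large integer $K_0$ and a prime $K>K_0^3$. Let $\Gamma\subset T^3$ be generated by $e_*/K$, where $e_*=K_0^2e_2+K_0e_3+e_4$. A tensor is \emph{admissible} if it is even and $\Gamma$-invariant.

\begin{prop}\label{prop:cap}
On $C(p)$ every element of $\cN_1$ is the limit, at the rate $t^{-2}$, of an admissible solution of $Lh=0$. On $C(p^\infty)$ there are no other bounded admissible solutions, and $P$ has no bounded kernel.
\end{prop}

\begin{proof}
On the Kasner end $\Delta(t^2/2)=2$, and $\log t$ is harmonic with non-zero flux. So there is an invariant even $f=t^2/2+O(\log t)$ with $\Delta f=2$. The required solutions are spanned by $g$ and $\nabla^2f$.

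Let $h$ be a bounded solution of $T^3$-weight $k\neq0$ which is $\Gamma$-invariant. Then $|k|\geq K_0$. Since $|\xi_j|\leq C(1+t)$ and $|\nabla\xi_j|\leq C$, we have $|k||h|\leq C(1+t)|\nabla h|+C|h|$. The curvature is $O((1+t)^{-2})$. So for large $K_0$ we get $\Delta|h|^2\geq(1+t)^{-2}|h|^2$, and $h=0$.

A bounded admissible solution is therefore $T^3$-invariant, and Lemma~\ref{lem:Weyl} applies with $X$ even. On the end $X$ equals its average up to rapidly decreasing terms. Hence $X=c't\partial_t+O(1/t)$, and $X=c'\nabla f$ by the maximum principle. Finally, a bounded solution of $PX=0$ is parallel by Bochner's formula, and so is zero.
\end{proof}

\subsection{The balancing condition}
Let $g_0$ be an Einstein metric invariant under a 2-torus. Near a free orbit choose coordinates $(x,\tau,s)$ in which the torus translates $(\tau,s)$ and $g_0=g_{\rm flat}+O(r)$. Put $\theta=8\pi m\partial_\tau$. Let $|\theta|$ be its length and $|\Pi|$ the area of the orbits, both functions of $x$.

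Let $U$ be invariant and compactly supported, with $U-m/r$ smooth. For the flat metric $B(US)=0$. So the linearization of $\Ric-\Lambda g$ at $g_0$, applied to $2US$, is the distribution $\mathsf e+4\pi mS\delta_{x=0}$, where $\mathsf e=O(r^{-2})$ is integrable.

\begin{lem}\label{lem:force}
For any invariant vector field $X$ one has $\int\langle\mathsf e,B^*X\rangle=\frac12X(|\theta||\Pi|)|_{x=0}$.
\end{lem}

\begin{proof}
By the Bianchi identity $B$ annihilates the distribution. Since $\tr S=2$, at $x=0$ we have
\[\langle S,B^*X\rangle=\langle S-g_0,\delta^*X\rangle=-2(\delta^*X)_{\tau\tau}-(\delta^*X)_{ss}=-X\log(|\theta||\Pi|).\qedhere\]
\end{proof}

\section{Simply connected 5-manifolds}\label{sec:top}

By S. Smale and D. Barden~\cite{Sm,Bar}, a closed simply connected 5-manifold is determined by the group $H_2$ together with $w_2:H_2\to\Z_2$. One has $W_3=0$ exactly when $w_2$ vanishes on the torsion. In that case the torsion is $\Z_{k_1}^2\oplus\dots\oplus\Z_{k_l}^2$, and the manifold is determined by $H_2$ and by whether it is spin.

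\subsection{Surgery on tori}
Let $\gamma\in SL(4,\Z)$ with $\gamma\equiv1\bmod 2K$. Form $M_0$ by attaching caps $C_A$ and $C_B$ to the ends of $I\times\R^4/\Z^4$, using the bases $(e_j)$ and $(\gamma e_j)$. The group $\Gamma\rtimes\Z_2$ acts on $M_0$.

Let $\Pi_1,\dots,\Pi_N\subset\Z^4$ be primitive sublattices of rank two, with primitive vectors $\theta_i\in\Pi_i$. In successive slices of the neck take the $\Gamma$-orbit of the subtorus spanned by $\Pi_i$. It consists of one torus if $e_*\in\Pi_i\bmod K$, and of $K$ parallel tori otherwise. Let $n$ be the total number of tori. Replace each neighborhood $T^2\times B^3$ by $D^2\times S^1\times S^2$, so that $\theta_i$ bounds the disk, and call the result $M$.

Let $V=\bigwedge^2\Z^4=H_2(T^4)$ with its intersection form, and put $V_0=\bigwedge^2\langle e_2,e_3,e_4\rangle$. A \emph{state} is an abelian group $G$ with a homomorphism $\varphi:V\to G$. The initial state is $V\to V/V_0$. A torus of class $\omega\in V$ changes a state to
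\begin{equation}\label{eq:state}
G'=G/\langle\varphi(\omega)\rangle\oplus\Z\Sigma,\qquad\varphi'(x)=\varphi(x)+(x\cdot\omega)\Sigma.
\end{equation}
After the last torus divide by $\varphi(\gamma V_0)$, and call the quotient $G_\infty$.

\begin{lem}\label{lem:hom}
The group $\pi_1(M)$ is the quotient of $\Z^4$ by the $\theta_i$ and by the $e_j,\gamma e_j$ with $j\geq2$. If it is trivial, then $H_2(M)\cong G_\infty\oplus\Z^{n+4}$ and $W_3(M)=0$. The manifold $M$ is spin if, and only if, some homomorphism $q:\Z^4\to\Z_2$ equals $1$ on $e_2,e_3,e_4$ and on all the $\theta_i$.
\end{lem}

\begin{proof}
The cap retracts onto the preimage of the axis. This is a cyclic chain of two copies of $S^3$ and two of $S^2\times S^1$, glued along circles. Hence $\pi_1(C)=\Z e_1$ and $H_2(C)=\Z^4$, and van Kampen's theorem gives $\pi_1(M)$. The kernel of $V\to H_2(C)$ has rank three and contains $V_0$. The group $H_2(C,\partial C)=H^3(C)$ is free. So $H_2(C)=V/V_0\oplus\Z$.

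The complement of the tori in the neck has $H_2=V\oplus\Z^n$, the second summand being generated by the meridian spheres. A class $x$ pushed past a torus acquires $x\cdot\omega$ times its meridian $\Sigma$, and the surgery kills $\omega$. This is (\ref{eq:state}). So in the Mayer--Vietoris sequence the cokernel in degree two is $G_\infty\oplus\Z^2$. The kernel in degree one is free of rank $(8+2n)-(6+n)$.

The torsion lies in the span of the tori and meridians, on which $w_2$ vanishes. Finally, spin structures on the neck correspond to homomorphisms $q$, with $q=1$ on the circles whose structure bounds.
\end{proof}

\subsection{Choice of the planes}
Call a state \emph{standard} with kernel $W$ if it has the form $V\to V/W\subset G_0\oplus V/W$, where $W$ is a primitive maximal isotropic sublattice. If $W\cdot\omega=\Z$, then (\ref{eq:state}) gives a standard state with the same $G_0$ and with kernel $(W\cap\omega^\perp)+\Z\omega$. A parallel copy of the preceding torus only adds a free summand to $G$.

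Write $e_{ij}=e_i\wedge e_j$. We begin with the five planes
\[e_{12},\quad(e_1+e_3)\wedge e_4,\quad(e_1+e_2)\wedge e_3,\quad(e_2+e_3)\wedge e_4,\quad e_{12}.\]
The successive kernels are
\[e_2\wedge\Z^4,\quad\textstyle\bigwedge^2\{x_1=x_3\},\quad(e_1+e_2+e_3)\wedge\Z^4,\quad\bigwedge^2\{x_2=x_3\},\quad W=e_1\wedge\Z^4.\]

Then we append pairs $(\omega,e_{12})$. Either $\omega=(e_1-ke_4)\wedge e_3$ with $k\geq1$, or $\omega=e_3\wedge e_*$, in which case we set $k=1$. In both cases $\omega\equiv ka\bmod W$ with $a\cdot e_{12}=1$. The first surgery kills $ka$ and introduces $\Sigma$. The second kills $\varphi'(e_{12})=k\Sigma$ and introduces $\Sigma'$. The new group is
\[G_0\oplus\Z_ka\oplus\Z_k\Sigma\oplus e_{12}^\perp/W\oplus\Z\Sigma'.\]
The new $\varphi$ vanishes on $W$, and its projection to the last two summands is an isomorphism from $V/W$. So the state is again standard with kernel $W$, and $G_0$ has gained $\Z_k^2$.

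Since $V=W\oplus V_0$, for $\gamma=1$ the group $G_\infty$ has torsion $\bigoplus\Z_k^2$ and rank $n-N$. The number $2n-N+4$, which will be $b_2$, is odd. A pair of the first kind raises it by $4K-2$, and a pair of the second kind by $2K$. These have greatest common divisor $2$. So $G_\infty\oplus\Z^{n+4}$ realizes every group $H_2$ allowed in Theorem~\ref{main}(i), with $c$ depending only on $K$.

Fix such a sequence $\Pi_1^0,\dots,\Pi_N^0$. Consecutive planes are transversal. Each contains one of $e_2,e_3,e_4$, and $\Pi_1^0=\Pi_N^0=\langle e_1,e_2\rangle$.

\subsection{Moving the planes}
Let $f$ be the standard flag of $\Q^4$. Choose complete rational flags $f_i$ containing $\Pi_i^0$, with $f_1=f_N=f$ and with consecutive flags in general position.

For $i<N$ take a basis $b_1,\dots,b_4$ in which $f_i$ is the standard flag and $f_{i+1}$ is the opposite one. Let $u_i$ fix $b_1,b_2$ and send $b_3\mapsto b_3+b_2$ and $b_4\mapsto b_4+b_1$. Then
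\begin{equation}\label{eq:flag}
\operatorname{dist}(u_i^kf_{i+1},f_i)=O(1/k).
\end{equation}
Let $u_N$ be the exponential of the shift $e_j\mapsto e_{j-1}$, where $e_0=0$.

\begin{lem}\label{lem:move}
Replace the $u_i$ by sufficiently divisible powers, so that in particular they are integral and $\equiv1\bmod2K$. For integers $n_i$ put $Y_i=u_1^{n_1}\cdots u_i^{n_i}$. Then $\Pi_i=Y_{i-1}\Pi_i^0$ and $\gamma=Y_N$ give the same $G_\infty$ and $n$ as the $\Pi_i^0$ and $\gamma=1$.
\end{lem}

\begin{proof}
Let $(G,\varphi)$ be the state after $\Pi_i^0$. By induction it suffices to show that it is isomorphic to $(G,\varphi u_i)$.

The kernel of $\varphi\otimes\Q$ is maximal isotropic and contains the class of $\Pi_i^0$. So it is $v\wedge\Q^4$ with $v\in\Pi_i^0$, or the exterior square of a hyperplane containing $\Pi_i^0$. For $i=N$ it is $e_1\wedge\Q^4$. In each case $u_i$ preserves it.

If $u_i-1$ is divisible enough, $\varphi(u_i-1)$ factors through the image of $\varphi$ in $G/\text{torsion}$ and extends to the saturation of that image. Extend it by zero on a complement. We get an endomorphism $A$ of $G$ with $(1+A)\varphi=\varphi u_i$. The map $1+A$ is the identity on the torsion and is unipotent modulo torsion, so it is invertible.
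\end{proof}

\section{The neck}\label{sec:neck}

Let $R\to\infty$, and take
\[\eta=e^{-R},\qquad n_i=\lceil\exp(R^{i+1})\rceil.\]
Thus $n_i$ dominates all powers of $n_{i-1}$ and of $1/\eta$. We write $a\lesssim b$ for $a\leq CR^Cb$, where constants may depend on the data of section~\ref{sec:top}.

For any Kasner exponents $p$ the metric
\begin{equation}\label{eq:g0}
g_0=dt^2+\sum_j(\sin2t)^{2p_j}(\cos2t)^{1-2p_j}dx_j^2,\qquad0<t<\pi/4,
\end{equation}
has $\kappa_j=\cot4t+(4p_j-1)/\sin4t$ and satisfies $\Ric=4g_0$. It is asymptotic to Kasner metrics, with exponents $p$ at $t=0$ and $p_j'=\frac12-p_{5-j}$ at $t=\pi/4$. Note that $(p^\infty)'=p^\infty$.

\subsection{Attaching the caps}
Let $J$ be the antidiagonal permutation matrix.

\begin{lem}\label{lem:Bruhat}
One has $\gamma=v^{-1}dJv'$, where $v,v'$ are lower unipotent and within $n_1^{-1+o(1)}$ of the identity, and $d$ is diagonal with $|d_j|=n_N^{5-2j+o(1)}$. The flag $v^{-1}f$ is within $n_i^{-1+o(1)}$ of $Y_{i-1}f_i$ for every $i$.
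\end{lem}

\begin{proof}
The upper right minors of $u_N$ are non-zero, so it has a factorization of this shape. Conjugating it by $\diag(n_N^{5/2-j})$ gives $u_N^{n_N}=v_1d'Jv_2$, with $v_1,v_2=1+O(1/n_N)$ and $|d_j'|\asymp n_N^{5-2j}$.

By (\ref{eq:flag}) and downward induction, $Y_{N-1}v_1f$ is within $n_i^{-1+o(1)}$ of $Y_{i-1}f_i$. The case $i=1$ gives $Y_{N-1}v_1=v^{-1}b$, with $b$ upper triangular and $\|b^{\pm1}\|=n_N^{o(1)}$. Finally $bd'J=dJv_3$, where $v_3$ is lower unipotent and within $n_N^{-1+o(1)}$ of the identity.
\end{proof}

Scale $C(p)$ by $\varepsilon$ and $C(p')$ by $\varepsilon'$. Let $y$ and $y'=\gamma^{-1}y$ be their lattice coordinates. Their ends match the two ends of (\ref{eq:g0}) to leading order under $x=Dy$ and $x=D'Jy'$, where
\[D=\diag(c_j\varepsilon^{1-p_j}),\qquad D'=\diag(\pm c_j'\varepsilon'^{\,1/2+p_j}).\]
Here $c_j,c_j'$ are positive continuous functions of $p$, and the signs are arbitrary.

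We choose the parameters so that $D'=Dd$. The determinant fixes $\varepsilon'\asymp\varepsilon$. The remaining equations are $\xi+O(1)=\log|d|$, for the trace-free vector $\xi=(\frac12-2p)\log(1/\varepsilon)$, which determines $p$ and $\varepsilon$. Brouwer's theorem gives a solution. It has $p\to p^\infty$ and
\[T:=\log(1/\varepsilon)=(\sqrt{20/3}+o(1))\log n_N\lesssim1.\]
Put $g_0$ on the neck by $x=Dvy=D'Jv'y'$.

Let $\varrho=\frac14\sin4t$, extended to be $\asymp\varepsilon$ on the cores of the caps, and let $w=\varrho/\varepsilon$. Interpolate between $g_0$ and the cap metrics on $1/\eta\leq w\leq2/\eta$. This gives an admissible metric on $M_0$, still denoted $g_0$, with $\Ric-4g_0=O(\eta\varrho^{-2})$. The slices satisfy
\begin{equation}\label{eq:slice}
\operatorname{Vol}T^4\asymp\varepsilon^3\varrho,\qquad\operatorname{diam}T^4\leq Cw^{-1/7}\varrho,
\end{equation}
and non-zero lattice vectors have length at least $c\varepsilon/w$.

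\subsection{Placing the tori}
Let $|\theta_i|$ and $|\Pi_i|$ denote length and area in the slice at $t$, and set $F_i=\log(|\theta_i||\Pi_i|)$.

\begin{prop}\label{prop:place}
Along a subsequence $R\to\infty$ one can choose the $\theta_i$ and times $t_1<\dots<t_N$ so that $M$ is the prescribed manifold and the following hold.
\begin{enumerate}
\item[(a)] $w(t_i)\geq n_i^{1/31}$ and $w(t_{i+1})/w(t_i)\to\infty$.
\item[(b)] At $t_i$ one has $|\theta_i||\Pi_i|\asymp\eta\varepsilon^3$, and $\Pi_i$ has a basis of length $o(|\theta_i|)$.
\item[(c)] For some small $c_0>0$, $\pm\varrho F_i'\geq c>0$ at $t_i\pm c_0\varrho(t_i)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $b,b'$ be the image under $Y_{i-1}$ of a fixed basis of $\Pi_i^0$. For some $j\in\{0,\dots,4\}$, each $x$-coordinate of $\vartheta=b+2jb'$ dominates, up to a constant, the same coordinate of $b$ and of $b'$. Put $\psi=|\vartheta||\Pi_i|/\varepsilon^3$. Then $\psi\geq cw^{-3}$, and $\varrho(\log\psi)'$ is bounded.

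On the side of $C_A$ a lattice vector $y$ has length $\asymp\varepsilon|\diag(w^{p_j})vy|$. The entries of $vb$ and $vb'$ are at most $n_i^{o(1)}$. By Lemma~\ref{lem:Bruhat} the last two are at most $n_i^{-1+o(1)}$. So at $w=n_i^{1/2}$ we have
\[\psi\leq n_i^{(p_1+2p_2)/2+o(1)}\leq n_i^{-1/10}.\]

For $i<N$ consider $w=\exp(R^{i+3/2})$. There the same estimate gives $|\Pi_{i+1}|\leq\varepsilon^2$. Transversality gives $|\Pi_i||\Pi_{i+1}|\geq\operatorname{Vol}T^4$. Since $|\vartheta|^2\geq c|\Pi_i|$, it follows that $\psi\geq1$ there. Let $t_i$ minimize $\psi$ between $w=1$ and this value. For $i=N$ minimize over the whole part of the neck where $w\geq1$. The bound $\psi\geq cw^{-3}$ gives (a).

Rescale at $t_i$. A subsequence of $\psi/\psi(t_i)$ converges to a real analytic function with a minimum at the base point. The limit is not constant, because near one end it behaves like a power whose exponent is a sum of three of the $p_j^\infty$. So its derivative changes sign at the base point.

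Let $\theta_i=m_i\vartheta+b'$, where $m_i$ is a prime with $\eta\leq m_i\psi(t_i)\leq2\eta$. Then $m_i\geq\eta n_i^{1/10}\to\infty$. So $|\theta_i|/m_i|\vartheta|\to1$ in the rescaled $C^1$ norm, and (b) and (c) follow.

For $i=1$ take $b=e_1$ and $b'=e_2$. The entry $\gamma_{14}=d_1$ is non-zero and has $\lesssim1$ prime factors. So we may choose $m_1\nmid\gamma_{14}$, and then $\pi_1(M)=1$ by Lemma~\ref{lem:hom}.

Finally $\theta_i\equiv b+b'\bmod2$. For $i>1$ this is any non-zero class of $\Pi_i^0/2\Pi_i^0$ we like. Let $q$ be the homomorphism equal to $1$ on $e_2,e_3,e_4$ and $\theta_1$. It is non-zero on each $\Pi_i^0$. So we can arrange either $q(\theta_i)=1$ for all $i$, or $q(\theta_2)=0$. Thus $M$ is spin or non-spin as prescribed.
\end{proof}

\subsection{The linear estimate}
Let $\cD$ stand for $L$ or $P$. For a positive function $\sigma$, let $\|f\|_\sigma$ be the supremum of $\sigma^{-1}$ times the scale invariant $C^{0,\alpha}$ norm of $f$. H\"older norms are taken on local universal covers, for the moment at the scale $\varrho$.

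\begin{lem}\label{lem:middle}
For the metric (\ref{eq:g0}), a bounded, invariant, even solution of $PX=0$ is zero. Such a solution of $Lh=0$ is a constant element of $\cN_2$.
\end{lem}

\begin{proof}
In the variable $\cos4t$ the equation $\Delta\phi+8\phi=0$ is Legendre's equation with $l(l+1)=\frac12$. It has no non-zero bounded solution. If $P(f\,dt)=0$ with $f$ integrable, a suitable primitive of $f$ is such a solution. So $f=0$.

Likewise $\tr h=0$. By (\ref{eq:L}) each $|h_{ij}|$ is a bounded convex function of $\log\tan2t$, and it vanishes. At both ends $h$ converges to an element of $\ker Q$ at a power rate. So $Bh=-(h_0'+Hh_0-\sum\kappa_jh_j)dt$ is integrable, and therefore zero.

As $|\kappa|^2=H^2+12$, the last equation of (\ref{eq:L}) becomes $h_0''+3Hh_0'=32h_0$. The same convexity argument gives $h_0=0$. Then $\sum h_j=\sum\kappa_jh_j=0$ and $\Delta h_j=0$.
\end{proof}

\begin{prop}\label{prop:back}
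Admissible sections on $M_0$ satisfy $\sup|u|\lesssim\|\cD u\|_{\varrho^{-2}}$.
\end{prop}

\begin{proof}
Otherwise there is a sequence with $\sup|u|=1$ and $\|\cD u\|_{\varrho^{-2}}\leq T^{-4}$. A subsequence converges on the two rescaled caps, and on $0<t<\pi/4$. The limits are the solutions described in Proposition~\ref{prop:cap} and Lemma~\ref{lem:middle}.

On either half of the neck put $\ell=\log w$ and $E=e^{-c\ell}+e^{-c(T-\ell)}$. By (\ref{eq:slice}), $u$ is within $O(E)$ of its average $\bar u$ over the slices, and $-\bar u''+Q\bar u=O(T^{-4}+E)$. Here $Q=1$ if $\cD=P$. Hence
\[\bar u=y+O(T^{-2}+E)\quad\text{in }C^1,\]
where $y$ is an affine function of $\ell$ with values in $\ker Q$. The values of $y$ at the two ends converge to the asymptotic values of the corresponding limits. For $P$ this already gives $\sup|u|\to0$.

For $L$ write $y=y_1+y_2$ with $y_i\in\cN_i$. Apply Green's formula on $\{\ell\leq R/2\}$ to $u$ and the solutions of Proposition~\ref{prop:cap}. It gives $y_1'=O(T^{-2})$. By Lemma~\ref{lem:middle}, $y_1\to0$ at the middle. So $y_1\to0$ uniformly.

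By (\ref{eq:L}) the $\cN_2$ component of $\bar u$ decouples along the whole neck, with operator $-\Delta$. So it is an affine function of $\log\tan2t$ from cap to cap, up to $O(T^{-2}+e^{-c\ell})$. By Proposition~\ref{prop:cap} the values of this affine function at both caps tend to zero. Thus $y\to0$, all three limits vanish, and $\sup|u|\to0$. This is a contradiction.
\end{proof}

\section{Einstein equation}\label{sec:Einst}

\subsection{The approximate metric}
Near the $i$-th torus we rescale so that $\varrho(t_i)=1$ and omit the index. We work in the slab $\Omega=\{|t-t_i|\leq\frac12\}$, whose universal cover has bounded geometry. The position of the torus is a parameter $\lambda$ with $|\lambda-t_i|\leq c_0$.

Let $g_{\rm flat}$ be $g_0$ with coefficients frozen at $t=\lambda$. Choose orthonormal linear coordinates $(x,\tau,s)$ for it, with $x_1=t-\lambda$, with $\tau,s$ along $\Pi$, and with $\theta=8\pi m\partial_\tau$. The quotient by $\Gamma$ and the torus of $\Pi$ is $\R\times\Theta$, where $\Theta$ is a flat 2-torus of area $A$. By (\ref{eq:slice}) and Proposition~\ref{prop:place},
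\[m\asymp\eta A,\qquad\operatorname{diam}T^4\leq\eta^{10},\qquad\log(1/m)\lesssim1.\]
So the injectivity radius of $\Theta$ is at least $cm\eta^{-11}$.

Let $r$ be the distance to the origin in $\R\times\Theta$. Let $\mathsf v(r)$ be the volume of the ball of radius $r$, and set
\[\mu=m/\mathsf v(r),\qquad\sigma=1/r+\mu,\qquad r_1=m/\eta.\]
The function $\mathsf v$ passes through cubic, quadratic and linear growth. Hence $r\mu$ is decreasing up to a constant factor, and $r^2\mu\leq C(m/r+\eta)$. For $r\leq2r_1$ we have $\sigma\asymp\mu\asymp m/r^3$. If $\av$ denotes the integral over $\Omega$ divided by the volume of the slice $t=\lambda$, then
\begin{equation}\label{eq:av}
\av\mu\lesssim\eta,\qquad\av\sigma\lesssim1.
\end{equation}
Outside the slabs put $r=\varrho$ and $\sigma=\varrho^{-2}$. From now on H\"older norms are taken at the scale $r$, and pointwise bounds include the corresponding H\"older bounds.

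Let $U$ solve $\Delta U=-4\pi m\delta_0$ on $\R\times\Theta$, with mean $-2\pi m|x_1|/A$ over $\Theta$. Summing over images gives $|\nabla^kU|\lesssim r^{2-k}\mu$, and $|U-m/r|\lesssim\eta^{11}$ for $r\leq2r_1$.

Let $\zeta(t)$ be supported well inside $\Omega$ and equal to $1$ for $|t-t_i|\leq2c_0$. Let $\chi$ vanish for $r\leq m$ and equal $1$ for $r\geq2m$. Let $\chi_1$ equal $1$ for $r\leq r_1$ and vanish for $r\geq2r_1$. For $r\geq2m$ define
\[\tilde g=g_0+2\zeta US+\chi_1\Bigl(g_S-g_{\rm flat}-\frac{2m}rS\Bigr).\]
For $r\leq2m$ cut off $\tilde g-g_S$ by $\chi$, and fill in with the quotient of $\Sch\times\R$ by $\Pi/\Z\theta$. Doing this for every $i$ gives an admissible metric $\tilde g$ on $M$, depending on $\lambda=(\lambda_1,\dots,\lambda_N)$.

For $r\leq2r_1$ we have $\tilde g-g_S=O(\eta^2)$, so the Ricci tensor is $O(\eta^2r^{-2})=O(\eta\mu)$. For $r\geq r_1$ the terms quadratic in $U$ are $\lesssim r^2\mu^2\lesssim\eta\mu$. Let $\mathsf e$ be the tensor of Lemma~\ref{lem:force} formed from $\zeta U$. Then $|\mathsf e|\lesssim r\mu$, and $\mathcal E=\Ric(\tilde g)-4\tilde g$ satisfies
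\begin{equation}\label{eq:err}
|\mathcal E-\chi\mathsf e|\lesssim\eta\mu\ \text{ on }\Omega,\qquad\|\mathcal E\|_\sigma\lesssim\eta\ \text{ on }M.
\end{equation}

Of the three solutions in Proposition~\ref{prop:Sch} only $\nabla^2\hat x_1$ is even. Let $Z_i$ be $m^{-1}\nabla^2\hat x_1$ times a radial bump function supported in $r\leq m$, placed on all tori of the $i$-th slab. Let $\pi_i(h)$ be the mean of $m^2\langle h,Z_i\rangle$ over $r\leq m$.

\subsection{The linear theory}
Operators now refer to $\tilde g$, and those of $g_0$ carry the subscript $0$. All sections are admissible. Put $\|u\|=\sup|u|+\|\cD u\|_\sigma$.

\begin{lem}\label{lem:lin}
The following estimates hold. If $\cD=P$, omit $a$, $Z$ and $\pi$.
\begin{enumerate}
\item[(a)] $|\nabla u|\lesssim r\sigma\|u\|$ and $|\nabla^2u|\lesssim\sigma\|u\|$.
\item[(b)] If $\cD u=f+f'$ with $f'$ supported in the slabs, then
\[\sup_{r\geq r_1}|u|\lesssim\|f\|_\sigma+\eta\bigl(\|f'\|_\mu+\sup|u|\bigr).\]
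\item[(c)] Let $\cD u=f+aZ$ on $\{r\leq r_1\}$, with $|u|\leq b$ on the boundary. Put $b'=b+\|f\|_\mu+|\pi(u)|$. Then on this set $|a|\leq Cb'$ and $|u|\leq b+Cb'(m/r)^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\|u\|=1$. Schauder estimates give $|\nabla^ku|\leq Cr^{-k}$ for $k\leq2$. This suffices outside the slabs and for $r\leq Cm$. Since $|\tilde g-g_0|\lesssim r^2\mu$, it also gives
\begin{equation}\label{eq:comp}
|\cD_0(\chi u)-\chi\cD u|\lesssim\mu\|u\|.
\end{equation}
So $|\cD_0(\chi u)|\lesssim\sigma$.

On the universal cover of $\Omega$, the potential estimate bounds $|\nabla(\chi u)|$ at a point by a constant plus $C\sum_ss\mathsf m_s$. Here $s$ runs over the dyadic radii, and $\mathsf m_s$ is the mean of $|\cD_0(\chi u)|$ over the ball of radius $s$. One has $\mathsf m_s\lesssim\sigma(\max(s,r))$. There are $\lesssim1$ radii above $r$, and $s\sigma(s)\leq Cr\sigma(r)$ for each of them. This proves the first bound. The second is the Schauder estimate for $u$ minus a constant tensor.

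(b) Let $\bar u$ be the average of $\chi u$ over the slices. Integrate (a) along the $t$-direction out to $|x_1|=\operatorname{diam}T^4$, and then along a slice. This gives
\[|\chi u-\bar u|\lesssim(m/r+\eta)\|u\|.\]
So it suffices to bound the section $u'=(1-\zeta)u+\zeta\bar u$ on $M_0$.

Let $b$ be the right side of (b). By (\ref{eq:comp}) and the smallness of the slices, $\cD_0u'$ is $\zeta\cD_0\bar u$ plus a term of norm $\lesssim b$. By (\ref{eq:av}) and (\ref{eq:comp}), $\zeta\cD_0\bar u$ is $\lesssim b$ in $L^1(dt)$. Solve the ordinary differential equation $\cD_0u''=\zeta\cD_0\bar u$ in each slab with $|u''|_{C^1}\lesssim b$, and cut $u''$ off outside the support of $\zeta$. Now apply Proposition~\ref{prop:back} to $u'-u''$.

(c) Kato's inequality gives $\Delta|u|\geq-C\mu(\sup|u|+|a|+\|f\|_\mu)$. For $Cm\leq r\leq r_1$ one has $\Delta(m/r)^{1/2}\leq-c\mu$. By the maximum principle it is therefore enough to show that $\sup|u|+|a|\leq Cb'$.

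If this fails, take a sequence with $\sup|u|+|a|=1$ and $b'\to0$. Rescale by $m$ and lift to $\Sch\times\R$. The barrier shows that a subsequence converges to a non-zero pair $(u,a)$ with $\cD u=aZ$ and $u=O(r^{-1/2})$. By Proposition~\ref{prop:place}(b) the rescaled lattices $\Pi$ become dense, so the limit is independent of $\tau$ and $s$. Pairing with $\nabla^2\hat x_1=O(r^{-2})$ gives $a=0$. Then Proposition~\ref{prop:Sch}, evenness and $\pi(u)=0$ give $u=0$, a contradiction.
\end{proof}

Combining (b) and (c), for large $R$ we obtain
\begin{equation}\label{eq:inv}
\|X\|\lesssim\|PX\|_\sigma,\qquad\|h\|+\sum|a_i|\lesssim\Bigl\|Lh-\sum a_iZ_i\Bigr\|_\sigma\quad\text{if all }\pi_i(h)=0.
\end{equation}
Both operators have index zero, so they are invertible.

\subsection{Proof of Theorem~\ref{main}(i)}
For $g=\tilde g+h$ put $\beta=B_{\tilde g}h$, and consider
\begin{equation}\label{eq:gauge}
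\Ric(g)-4g+\delta_g^*\beta=\sum a_iZ_i,\qquad\pi_i(h)=0.
\end{equation}
The left side is $\mathcal E+\frac12Lh+\mathcal Q(h)$. The remainder $\mathcal Q$ consists of terms $h*\nabla^2h$, $\nabla h*\nabla h$ and $\mathrm{Rm}*h*h$, with coefficients smooth in $h$. Since $r^2\sigma\leq C$ and $|\mathrm{Rm}|\lesssim\sigma$, Lemma~\ref{lem:lin}(a) gives
\[\|\mathcal Q(h)-\mathcal Q(h')\|_\sigma\lesssim(\|h\|+\|h'\|)\|h-h'\|.\]
By (\ref{eq:err}), (\ref{eq:inv}) and the contraction principle, (\ref{eq:gauge}) has a solution with $\|h\|+\sum|a_i|\lesssim\eta$. It is smooth and depends continuously on $\lambda$.

The same product estimates give $\|(P_g-P)X\|_\sigma\lesssim\eta\|X\|$. So $P_g$ is invertible. The Bianchi identity gives
\begin{equation}\label{eq:Bianchi}
P_g\beta=2\sum a_jB_gZ_j.
\end{equation}
Thus $g$ is Einstein as soon as all the $a_j$ vanish. To detect them, define in the $i$-th slab
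\[\mathcal F_i=\av\langle\beta,\chi P_0(\zeta\partial_t)\rangle_g,\]
the integral being taken with the volume form of $g$.

\begin{lem}
If all the $\mathcal F_i$ vanish, then so do all the $a_j$.
\end{lem}

\begin{proof}
Let $X_i$ solve $P_gX_i=\chi P_0(\zeta\partial_t)$, and put $W=X_i-\chi\zeta\partial_t$. Then $\|X_i\|\lesssim1$ and $PW=f+f'$. Here $\|f\|_\sigma\lesssim\eta$, and $f'$ is supported in the $i$-th slab with $|f'|\lesssim\mu$. For $r\leq r_1$ one even has $|f'|\leq C\mu$.

By Lemma~\ref{lem:lin}(b), $W\to0$ for $r\geq r_1$. By (c), $X_i\to0$ on the regions $r\leq r_1$ of the other slabs. On the $i$-th region $|W|\leq o(1)+C(m/r)^{1/2}$. So after rescaling $X_i$ converges there to a solution of $PX=0$ asymptotic to $\partial_{x_1}$. By Proposition~\ref{prop:Sch} this is $\nabla\hat x_1$.

Therefore $\int\langle Z_j,B_g^*X_i\rangle=\mathsf c_j(\delta_{ij}+o(1))$ with $\mathsf c_j>0$, and this matrix is invertible. By (\ref{eq:Bianchi}), $\mathcal F_i$ is a non-zero multiple of $\sum_ja_j\int\langle Z_j,B_g^*X_i\rangle$.
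\end{proof}

It remains to compute $\mathcal F_i$. Write $\doteq$ for equality up to terms $\lesssim\eta^2$. By Lemma~\ref{lem:lin}(a), (\ref{eq:av}) and $P_0B_0=B_0L_0$,
\[\mathcal F_i\doteq\av\langle B_0(\chi h),P_0(\zeta\partial_t)\rangle=\av\langle L_0(\chi h),B_0^*(\zeta\partial_t)\rangle.\]
By (\ref{eq:err}), (\ref{eq:comp}) and (\ref{eq:gauge}) we have $|L_0(\chi h)+2\chi\mathsf e|\lesssim\eta\mu+\eta^2\sigma$. Lemma~\ref{lem:force}, summed over the parallel tori, now gives
\[\mathcal F_i\doteq-\frac{8\pi m}A\,F_i'(\lambda_i).\]

Since $m/A\asymp\eta$, Proposition~\ref{prop:place}(c) shows that $\mathcal F_i$ has opposite signs on the two faces $\lambda_i=t_i\pm c_0$ of the parameter cube. By the Poincar\'e--Miranda theorem the $\mathcal F_i$ have a common zero, and there $\Ric(g)=4g$. The volume is $O(\varepsilon^3)$ by (\ref{eq:slice}), and so tends to zero. \qed

\section{Examples which do not bound}\label{sec:Wu}

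We prove Theorem~\ref{main}(ii). Realize $X_{-1}$ as the space of symmetric matrices $\mathsf A\in SU(3)$, with its symmetric metric $g_0$ scaled so that $\Ric=4g_0$. The diagonal torus $T^2$ acts by $\mathsf A\mapsto t\mathsf At$. In this section all tensors are invariant under $T^2$ and under complex conjugation.

\subsection{The Wu manifold}
We use three known facts.
\begin{itemize}
\item The first eigenvalue of $X_{-1}$ is $80/9>8$.
\item Its infinitesimal Einstein deformations form a copy of $\mathfrak{su}(3)$~\cite{Koi}.
\item Each non-zero deformation is obstructed at second order~\cite{HSS}.
\end{itemize}

By the first fact $\ker P$ consists of Killing fields. Those commuting with $T^2$ are reversed by conjugation. So $P$ is invertible on invariant fields, and the kernel $\cK$ of $L$ consists of transverse traceless tensors.

The $T^2$-invariant deformations form the standard two-dimensional representation of the Weyl group. The obstruction is an equivariant quadratic map $\mathsf q$ of this plane to itself. So it is a non-zero multiple of $\bar a^2$ in a complex coordinate. Conjugation acts on the plane by a sign and commutes with $\mathsf q$, hence it acts trivially. Thus $\dim\cK=2$, the map $\mathsf q$ has degree $-2$, and there are invariant metrics $g_a=g_0+a+O(|a|^2)$, $a\in\cK$, with
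\[\Ric(g_a)-4g_a=\mathsf q(a)+O(|a|^3).\]

Conjugation fixes the surface of matrices $2\mathsf n\mathsf n^t-1$, where $\mathsf n\in S^2$. Put $\alpha_i=\mathsf n_i^2$. When all $\alpha_i>0$ the orbit is free. For $\vartheta\in\mathfrak t=\{\sum\vartheta_i=0\}$ the Killing field has squared length proportional to $\sum(\vartheta_i+\vartheta_j)^2|\mathsf A_{ij}|^2$. On the surface this gives, up to constant factors,
\[|\vartheta|^2=\sum\vartheta_i^2-2\sum_{i<j}\alpha_i\alpha_j(\vartheta_i-\vartheta_j)^2,\qquad|\Pi|^2=\tfrac19+12\prod(\alpha_i-\tfrac13).\]

\begin{lem}
For every $N$ there are $\vartheta^1,\dots,\vartheta^N\in\mathfrak t$ such that the functions $|\vartheta^i||\Pi|$ have non-degenerate critical points on this surface, lying on distinct free orbits.
\end{lem}

\begin{proof}
Take $\vartheta=(1,-1,0)$, $u=\alpha_3-\frac13$ and $v=(\alpha_1-\alpha_2)^2$. Then $|\vartheta|^2|\Pi|^2$ is proportional to
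\[f=(\tfrac13+u+v)(\tfrac19+3u^3-3uv).\]
The point $(u,v)=(\frac1{15},\frac2{25})$ is critical, and all $\alpha_i$ are positive there. It is non-degenerate because $f_{uu}=\frac{22}{125}$ and $f_{vv}=-\frac25$ have opposite signs.

So the critical point persists and depends analytically on $\vartheta$. If it did not move, the derivatives there of the quadratic form $|\vartheta|^2$ would all be proportional to the form. This is impossible, since the form determines the $\alpha_i\alpha_j$ and so is an immersion of the surface.
\end{proof}

\subsection{Gluing}
Let $\epsilon\to0$. Put $\theta_i=\epsilon\vartheta^i$ and $a=\epsilon^{1/2}a'$. The parameters are $a'$ in a large fixed disk, and points $\lambda_i$ in small disks about the critical points.

Near the orbit of $\lambda_i$ choose coordinates $(x,\tau,s)$ with $g_a=g_{\rm flat}+O(r)$ and $\theta_i=8\pi m\partial_\tau$. Conjugation reverses $x_3,\tau,s$. With $\chi$ as before and $\zeta(x)$ a fixed cut-off function, set
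\[\tilde g=g_{\rm flat}+\zeta(g_S-g_{\rm flat})+\chi(g_a-g_{\rm flat}).\]
Invariant tensors do not depend on the lattice. So we may solve the equation first, with the smoothness conditions of $\Sch\times\R$ at $r=m/2$, and choose the lattice afterwards.

Extend $r$ to be $\asymp1$ away from these orbits. Measure sections with the weight $r^{-1/4}$, and right hand sides with the weight $r^{-9/4}$. The error $\mathcal E$ is $O(\epsilon r^{-2})$. Let $Z_{ij}$, $j=1,2$, be the cut-offs of $m^{-1}\nabla^2\hat x_j$ at the $i$-th orbit.

The operator $P$ has a uniformly bounded inverse. So does $L$, restricted to tensors orthogonal to $\chi\cK$ and the $Z_{ij}$, and taken modulo these. Indeed, a contradicting sequence would have a non-zero limit of size $O(r^{-1/4})$ on one of three spaces.
\begin{itemize}
\item On $X_{-1}$ the singularities are removable, and the limit is excluded by the description of the kernels above.
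\item On $\R^3\setminus\{0\}$ there is no such harmonic function.
\item On $\Sch\times\R$ it is excluded as in Lemma~\ref{lem:lin}(c).
\end{itemize}

The quadratic terms lose only a factor $\epsilon^{-1/4}$. So the contraction principle solves
\[\Ric(g)-4g+\delta_g^*\beta=\chi b+\sum a_{ij}Z_{ij},\qquad b\in\cK,\]
with $g=\tilde g+h$, $\beta=B_{\tilde g}h$, $h=O(\epsilon r^{-1/4})$ and $b=O(\epsilon)$. The operator $P_g$ is still uniformly invertible.

Let $X_{ij}=\zeta\partial_{x_j}$ at the $i$-th orbit, and put $\mathcal F_{ij}=\int\langle\beta,\chi P_{g_a}X_{ij}\rangle_g$. Interpolate between $X_{ij}$ and $\nabla\hat x_j$ at $r\asymp\epsilon^{1/2}$. The result solves $P_gX=\chi P_{g_a}X_{ij}$ up to an error of norm $O(\epsilon^{1/2})$. So the exact solution differs from it by $O(\epsilon^{1/2}r^{-1/4})=o(1)$. As in section~\ref{sec:Einst}, if $b$ and all the $\mathcal F_{ij}$ vanish, then so do the $a_{ij}$, and $g$ is Einstein.

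Now divide by $\epsilon$ and pass to the limit. The tensor $\mathcal E/\epsilon$ tends to $\mathsf q(a')+\sum\mathsf e_i$, where $\mathsf e_i$ is the tensor of Lemma~\ref{lem:force} for $\vartheta^i$. Any limit $(h',b')$ of $(h,b)/\epsilon$ satisfies
\[\tfrac12L_0h'+\mathsf q(a')+\sum\mathsf e_i=b'.\]
This holds in the sense of distributions on $X_{-1}$, because $h'=O(r^{-1/4})$.

Pair it with $\cK$ and with $B_0^*X_{ij}$. Since $B_0\cK=0$, we find that, uniformly in the parameters,
\[b/\epsilon\to\mathsf q(a')+\mathsf k(\lambda),\qquad\mathcal F_{ij}/\epsilon\to-\partial_{x_j}(|\vartheta^i||\Pi|)(\lambda_i).\]
Here $\mathsf k$ is bounded independently of $a'$. If the disk of $a'$ is large, the limit map has degree $\pm2$. So for small $\epsilon$ there is a zero, and we have an Einstein metric. All estimates are uniform for the $\vartheta^i$ in small open sets.

\subsection{The manifolds}
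Fix such an $\epsilon$, and identify the lattice of $T^2$ with $\Z^2$ by the simple coroots. For a large prime $\mathsf p$ let $\Pi=\Z^2+\Z(1,k)/\mathsf p$, where $k=\lfloor\sqrt{\mathsf p}\rfloor$.

An element $t\in T^2$ of odd order with a fixed point has some $t_i=1$. So $\Pi/\Z^2\cong\Z_{\mathsf p}$ acts freely. The quotient $X$ has $\pi_1=\Z_{\mathsf p}$ and $H_2=\Z_2$. As $\mathsf p\to\infty$ the primitive vectors of $\Pi$ become dense in $\mathfrak t$, so we may take the $\theta_i$ to be primitive. Our metric then descends to a smooth Einstein metric on the manifold $M$ obtained from $X$ by $N$ surgeries. Its volume is $O(1/\mathsf p)$.

The vector $\theta_1$ is too short to lie in $\Z^2$, so $\pi_1(M)=1$. Let $X'$ be the complement of the tori in $X$. There is an exact sequence $0\to\Z^N\to H_2(X')\to\Z_2$. A parallel copy of each torus bounds in $X'$, since it can be moved to an orbit with circle isotropy. As in Lemma~\ref{lem:hom} it follows that $H_2(M)=H_2(X')\oplus\Z^N$. So $b_2(M)=2N$, and the torsion has order at most two.

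Finally, $M$ is bordant to $X$, and $X_{-1}$ covers $X$ with odd degree. Hence $w_2w_3[M]\neq0$, and in particular $W_3(M)\neq0$. The torsion is therefore $\Z_2$, and $M\cong X_{-1}\#2NM_\infty$ by~\cite{Bar}. \qed

\end{document}
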